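\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{\|#1\|_{\mathcal A}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\allowdisplaybreaks \numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
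\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Hard Spheres with Vanishing Noise]
{Linearized Euler Equations for Hard Spheres at Fixed Density with
Vanishing Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study equilibrium fluctuations of a gas of hard spheres in
dimension $d\ge2$, at a small density which stays fixed as the volume
grows. The velocities receive independent random kicks whose
accumulated size over a macroscopic time tends to zero. We prove that
if it does so slowly enough, then the fluctuations of mass, momentum
and energy obey the linearized compressible Euler equations with the
hard-sphere equation of state. A noise this weak cannot create local
equilibrium, and it is the collisions that do so. The proof carries
over to many-particle systems the principle behind relaxation
enhancement: a weak diffusion removes all conserved quantities of a
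fast flow except those in $H^1$. We combine it with a theorem on the
infinite deterministic gas, which states that its only extensive
conserved quantities in $H^1$ are the $d+2$ classical ones.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the propagation of sound in a gas of hard spheres
at fixed density. We let $d\ge 2$ and place spheres of unit diameter
and mass on the torus $\bbT_L\equiv(\bbR/L\bbZ)^d$, with $L$ a large
integer. A configuration $\omega$ is a set of particles
$\xi_i=(x_i,v_i)$ with $|x_i-x_j|\ge1$ for $i\neq j$. The particles
move freely and collide elastically, and we denote the resulting flow
by $\Phi_t$. It preserves the Gibbs measure $\mu_L$, which is the
Poisson process with intensity
\[
d\sigma\equiv z\,M(v)\,dx\,dv,\qquad
M(v)\equiv(2\pi)^{-d/2}e^{-|v|^2/2},
\]
conditioned on the absence of overlaps. The generator $X$ of the group
$F\mapsto F\circ\Phi_t$ is thus skew-adjoint on $L^2(\mu_L)$. The
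activity $z$ does not depend on $L$. We assume throughout that
\begin{equation}\label{small}
0<z<|B_2|^{-1},
\end{equation}
where $B_r$ is the ball of radius $r$ about the origin.

We measure time in the macroscopic unit $L$, and perturb the motion as
follows. At the rings of its own Poisson clock of rate $n$, each
particle has its velocity $v$ replaced by $e^{-s}v+\sqrt{1-e^{-2s}}\,g$,
where $g$ is a new standard Gaussian vector and $s\equiv\theta/n$.
This defines a Markov process with generator
\begin{equation}\label{gen}
\cL\equiv LX-nS,\qquad S\equiv\sum_i\big(1-e^{-s\Gamma_i}\big),\qquad
\Gamma_i\equiv-\Delta_{v_i}+v_i\cdot\nabla_{v_i},
\end{equation}
which we start from its invariant measure $\mu_L$. In a unit of time a
particle has on the order of $L$ collisions, while for $\theta\le 1$
all its kicks together amount to a change of velocity of order
$\sqrt\theta$. We are interested in the case $\theta\to0$. Of the rate
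$n=n_L$ we only ask that
\begin{equation}\label{rate}
n_L\to\infty,\qquad n_L/L^2\to0 .
\end{equation}
For instance, $n_L=\log\log L$ is allowed.

Let $N$ be the number of particles. The density, compressibility, and
pressure of the gas are
\[
\rho\equiv\lim_{L\to\infty}L^{-d}\,\bbE N,\qquad
\chi\equiv\lim_{L\to\infty}L^{-d}\Var N,\qquad
p\equiv\int_0^z\rho(z')\,\frac{dz'}{z'} .
\]
Put $c_0(v)\equiv1$, $(c_1(v),\dots,c_d(v))\equiv v$, and
$c_{d+1}(v)\equiv(|v|^2-d)/2$. For $k\in2\pi\bbZ^d\setminus\{0\}$, the
fluctuation fields $Y=(Y_0,\dots,Y_{d+1})$ are
\[
Y_a\equiv L^{-d/2}\sum_j e^{-ik\cdot x_j/L}c_a(v_j),
\]
and we write $Y(t)$ for their value at time $t$. Their covariance
tends to $\Sigma\equiv\diag(\chi,\rho,\dots,\rho,d\rho/2)$. They are
expected to evolve as the Fourier coefficients of a solution
$(\varrho,m,\varepsilon)$ of
\begin{equation}\label{euler}
\partial_t\varrho+\nabla\cdot m=0,\qquad
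\partial_tm+\frac\rho\chi\nabla\varrho+\frac{2p}{d\rho}\nabla\varepsilon
=-\theta m,\qquad
\partial_t\varepsilon+\frac p\rho\nabla\cdot m=-2\theta\varepsilon .
\end{equation}
We write this system as $y'=A_\theta y$ after replacing $\nabla$ by
$ik$. For $\theta=0$ these are the linearized Euler equations, with
sound speed $(\rho/\chi+2p^2/(d\rho^2))^{1/2}$.

Deriving these equations for a real gas is a long-standing problem,
and we refer to \cite[Part I, Chapter 7]{Sp} and \cite{PS} for its
history. The obstacle is that one has to exclude conserved quantities
other than mass, momentum and energy (see also \cite{Do}). There are
two established ways around it. One is to let the volume fraction tend
to zero and pass through the Boltzmann equation
\cite{BGS,BGSS,DHM}, which leads to the ideal gas law. The other, due
to Olla, Varadhan and Yau \cite{OVY} (see also \cite{FFL,LO}), is to
add a conservative noise whose strength diverges on the macroscopic
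time scale, so that the noise supplies the missing ergodicity. Olla
and Xu \cite{OX} obtained the linearized Euler equations in this way
for a chain of oscillators. Their noise has strength of order $L$ and
acts on positions as well as velocities, and they left open even the
case of a noise acting on velocities alone. Our goal is to solve the
corresponding problem for the hard-sphere gas, and to do so with a
noise whose strength tends to zero.

\begin{definition}\label{def}
We say that the gas has {\it Euler fluctuations} if for each
$k\in2\pi\bbZ^d\setminus\{0\}$ and each $T>0$,
\[
\lim_{L\to\infty}\ \sup_{0\le t\le T}
\bbE\big|Y(t)-e^{tA_0}Y(0)\big|^2=0 .
\]
\end{definition}

Our main result is

\begin{theorem}\label{main}
Let $d\ge2$ and assume \eqref{small} and \eqref{rate}. There is a
sequence $\theta^*_L\to0$ such that the gas has Euler fluctuations
whenever $\theta=\theta_L$ satisfies $\theta_L\ge\theta_L^*$ and
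$\theta_L\to0$.
\end{theorem}

{\it Remarks.} 1. To our knowledge, this is the first derivation of
Euler-scale hydrodynamics for a gas at fixed density in dimension
$d\ge2$ in which the noise is too weak to produce local equilibrium.
For $d=3$, condition \eqref{small} allows volume fractions slightly
above one percent.
\smallskip

2. We do not prove the theorem for $\theta=0$, and that case remains
open. The proof also gives no rate for $\theta_L^*$.
\smallskip

The following example shows that the collisions are responsible for
the result.

\begin{example}
Remove the hard cores but keep the noise, with $\theta_L\to0$. The
particles are then independent, and
$\bbE\,Y_0(t)\overline{Y_0(0)}\to z e^{-|k|^2t^2/2}$. This is the
correlation function of free streaming, and no sound waves appear.
\end{example}

Theorem \ref{main} will be deduced from a result for noise of fixed
macroscopic strength.

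\begin{theorem}\label{fixed}
Let $d\ge2$, assume \eqref{small} and \eqref{rate}, and fix $k$. Then
\begin{equation}\label{sde}
Y(t)=Y(0)+\int_0^tA_\theta Y(t')\,dt'+\cM(t)+\cR(t),
\end{equation}
where $\cM$ is a martingale with $\bbE|\cM(t)|^2\le C(d,z,k)\theta t$,
and $\bbE|\cR(t)|^2\to0$ as $L\to\infty$, uniformly for bounded $t$
and for $\theta$ in compact subsets of $(0,\infty)$. In particular,
$\bbE\,Y(t)Y(0)^*\to e^{tA_\theta}\Sigma$ for each fixed $\theta>0$.
\end{theorem}

The idea of the proof comes from the theory of relaxation enhancement
of Constantin, Kiselev, Ryzhik and Zlato\v s \cite{CKRZ} and of
Kiselev, Shterenberg and Zlato\v s \cite{KSZ}. They showed that when a
fast unitary evolution is combined with a fixed diffusion, the only
obstructions to immediate relaxation are its eigenfunctions in $H^1$.
Rough eigenfunctions do not matter, so one does not need to know
whether the evolution is ergodic. The generator \eqref{gen} has the
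same form. Their theorems do not apply to it, because there is no
compactness as $L\to\infty$ and grazing collisions destroy $H^1$
regularity. A weak version of the principle survives nevertheless
(Lemma \ref{relax}), and it reduces Theorem \ref{fixed} to a question
about the deterministic gas, which we now formulate.

Let $\mu$ be the Gibbs measure in $\bbR^d$. The infinite gas has a
$\mu$-preserving flow \cite{Al2}, which we again denote by $\Phi_t$. A
function is {\it local} if it depends only on the particles in a
bounded set, and $(\tau_xF)(\omega)\equiv F(\omega-x)$. Following
\cite{Sp}, we let $H$ be the Hilbert space of extensive observables.
It is obtained from the local functions in $L^2(\mu)$ by factoring out
null vectors and completing with respect to
\[
\la F,G\ra_H\equiv\int_{\bbR^d}\Cov(F,\tau_xG)\,dx .
\]
Inner products and covariances are conjugate-linear in the first
argument. With $\alpha\equiv1_{B_1}/|B_1|$ and $c\in L^2(M\,dv)$, we put
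\[
q[c]\equiv\sum_i\alpha(x_i)c(v_i),\qquad q_a\equiv q[c_a],\qquad
\cQ\equiv{\rm span}\{q_0,\dots,q_{d+1}\}\subset H .
\]
We call $\psi\in H$ {\it conserved} if
$\la F\circ\Phi_t,\psi\ra_H=\la F,\psi\ra_H$ for all $t$ and all
bounded local $F$. (We will see that $F\circ\Phi_t$ defines an element
of $H$.) We write $\psi\in H^1$ if $\psi$ has a square integrable weak
gradient in the velocities. This means that there are measurable
vectors $b_i=b(\xi_i,\omega\setminus\xi_i)$ with
$\bbE\sum_{x_i\in B_r}|b_i|^2<\infty$ for all $r$, such that
\begin{equation}\label{H1}
\Big\la\sum_i(\nabla_v\cdot f-v\cdot f)(\xi_i)\,h(\omega\setminus\xi_i),
\ \psi\Big\ra_H
=-\bbE\sum_ih(\omega\setminus\xi_i)\,f(\xi_i)\cdot b_i
\end{equation}
for all $f\in C_c^\infty(\bbR^{2d};\bbR^d)$ and all bounded real local
$h$.

\begin{theorem}\label{rigid}
Let $d\ge2$ and assume \eqref{small}. Then every conserved
$\psi\in H^1$ belongs to $\cQ$.
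\end{theorem}

No regularity in the positions and no rate of spatial decay is
required of $\psi$. The closest earlier result we know is that of
Gurevich and Suhov \cite{GS}, who classified stationary states within
a class of Gibbs states with regular many-body potentials. Our proof
rests instead on the monotone quadratic form for semi-dispersing
billiards, which is a basic tool in the work of Sinai and Chernov
\cite{SC} on finitely many balls.

Let us show how the main result follows from Theorem \ref{fixed}.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $L_1<L_2<\dots$ so that $\bbE|\cR(t)|^2\le1/j$ whenever
$L\ge L_j$, $\theta\in[1/j,1]$, $|k|\le j$, and $t\le j$. Put
$\theta_L^*\equiv1/j$ for $L_j\le L<L_{j+1}$. If
$\theta^*_L\le\theta_L\to0$, then $\cR(t)$, $\cM(t)$ and
$(A_{\theta_L}-A_0)Y(t)$ tend to zero in mean square, uniformly for
bounded $t$. It remains to apply Gronwall's inequality to \eqref{sde}.
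\end{proof}

We prove Theorem \ref{rigid} in Section \ref{rigidsec} and Theorem
\ref{fixed} in Section \ref{fluctsec}.

\section{Proof of Theorem \ref{rigid}}\label{rigidsec}

We will show that the gradient $b$ solves the linearized equations of
motion. Dispersion then forces it to be constant between collisions,
and this implies that $\psi$ does not depend on the positions.

We first collect some standard facts about the Gibbs measures. They
hold for $\mu$ and $\mu_L$, with constants that are independent of $L$
and remain valid when $z$ is decreased. For $r\ge1$, let $\cF_r$ be
generated by the particles with centers in $B_r$, and let $\|\cdot\|$
be the $L^2$ norm. The Georgii--Nguyen--Zessin formula \cite{NZ} reads
\begin{equation}\label{gnz}
\bbE\sum_{\xi\in\omega}G(\xi,\omega\setminus\xi)
=\int\bbE\big[G(\xi,\eta)\,1_{\{\dist(x,\eta)>1\}}\big]\,d\sigma(\xi),
\end{equation}
where $\eta$ also has the Gibbs distribution. It can be iterated to
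treat sums over tuples. A {\it chain} is a sequence of distinct
particles with consecutive distances at most $2$, and a {\it cluster}
is a maximal set of particles connected by chains. By \eqref{gnz},
\begin{equation}\label{chain}
{\rm Prob}\,(\text{a chain of $l+1$ particles starts in }\Lambda)
\le z|\Lambda|\,(z|B_2|)^l,
\end{equation}
which decays exponentially in $l$ by \eqref{small}.

Since $z|B_1|<1$, the measure $\mu$ is unique, hence invariant under
Euclidean motions. Moreover, changing the configuration outside
$B_{r+l}$ changes the conditional law of the configuration in $B_r$ by
at most $Cr^de^{-cl}$ in total variation. (This follows from the
construction in \cite{FFG}, where the configuration in $B_r$ is
determined by a set of ancestors dominated by a branching process with
mean offspring $z|B_1|$ and steps of length at most one.) The usual
covariance inequality for uniform mixing gives
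\begin{equation}\label{mix}
|\Cov(F,G)|\le Cr^{d/2}e^{-cl}\|F\|\,\|G\|
\end{equation}
if $F$ is $\cF_r$-measurable and $G$ depends only on the particles
outside $B_{r+l}$ (with $r+l\le L/3$ on the torus). It also follows
that $\mu_L\to\mu$ in total variation on each $\cF_r$. On
non-overlapping configurations in $B_r$, the densities of these laws
with respect to the Poisson law lie between two positive constants
depending on $r$.

From \eqref{mix} we obtain $\|F\|_H\le Cr^{d/2}\|F\|$ for
$\cF_r$-measurable $F$. Let $\cA$ be the space of $F\in L^2(\mu)$ with
\[
\tn F\equiv\|F\|+\sup_{r\ge1}r^{2d}\big\|F-\bbE[F|\cF_r]\big\|<\infty .
\]
Summing the increments of $\bbE[F|\cF_{2^jr}]$ over $j\ge0$, we see
that each $F\in\cA$ defines an element of $H$, and that for all $r\ge 1$,
\begin{equation}\label{embed}
\|F\|_H\le Cr^{d/2}\|F\|+Cr^{-d}\tn F .
\end{equation}
Thus a sequence which is bounded in $\cA$ and converges in $L^2(\mu)$
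also converges in $H$.

Next we need the locality of the dynamics, which we obtain by the
classical method of partial flows (compare \cite{Al2}). For a ball
$\Lambda$, let $\Phi^\Lambda_t$ be the flow in which the particles
with centers outside $\Lambda$ are frozen. The others collide with
each other and are reflected specularly from $\partial\Lambda$ and from
the frozen spheres. Write $\Phi^r\equiv\Phi^{B_r}$. These flows and the
flow on the torus are finite-dimensional billiards. They are therefore
defined almost everywhere and preserve the Gibbs measure, and almost
every trajectory has only binary non-grazing collisions, finitely many
in finite time \cite{Al1}, \cite[Chapter 6]{CFS}.

A {\it collision path} is a path in space-time that follows particles
forward or backward in time, and may pass from one particle to another
at their collision. Its length is the total time traveled.

\begin{lemma}\label{local}
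Fix $T,K>0$. Let $\Psi$ be either $\Phi^\Lambda$ with
$B_r\subset\Lambda\subset B_{2r}$ (in $\bbR^d$, or in $\bbT_L$ with
$L\ge10r$), or the flow on $\bbT_L$ with $10r\le L\le20r$. Outside an
event of probability $C_{T,K}r^{-K}$, the following hold.

(a) The configurations $\Psi_t\omega$ and $\Phi^r_t\omega$ agree in
$B_{r/2}$ for all $|t|\le T$.

(b) Each collision path of $\Phi^r$ of length at most $T$ that starts
in $B_{r/8}$ at time $0$ stays in $B_{r/4}$.
\end{lemma}

\begin{proof}
We can assume that $r$ is large. Let $a\equiv r^{1/(d+4)}$. Call a
configuration tame if no particle in $B_{2r}$ (in the last case, in
$\bbT_L$) has speed above $a$ or starts a chain of more than $a$
particles. By \eqref{gnz} and \eqref{chain}, this fails with
probability at most $Cr^de^{-ca}$.

In a tame configuration the cluster of a moving particle lies within
distance $2a$ of it. So it has at most $Ca^d$ members, and the moving
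ones have total energy at most $Ca^{d+2}$. This energy is conserved
until two clusters interact, and distinct clusters are more than $2$
apart. Let $\delta\equiv c'a^{-1-d/2}$ with $c'$ small. It follows that
during a time $2\delta$, forward or backward, no particle moves by
more than $1/4$ and the clusters evolve independently. By invariance
of the measure, outside an event of probability $C_{T,K}r^{-K}$ both
flows are tame at all multiples of $\delta$ in $[-T-1,T+1]$.

Suppose that at one of these times they agree in $B_{r'}$, where
$r'\le r$. A particle which visits $B_{r'-2a-4}$ within time $\delta$
belongs to a cluster contained in $B_{r'-3}$. This is a cluster for
both flows and it meets no wall, so it evolves identically under both.
Hence the radius of agreement decreases by at most $2a+4$ in each
step. The total loss is at most $C_Ta/\delta=C_T'\sqrt r$, which proves
(a). A piece of a collision path of length $\delta$ stays within one
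cluster of the nearest multiple of $\delta$. Its displacement is thus
at most $2a+1$, and (b) follows in the same way.
\end{proof}

By the Borel--Cantelli lemma, the flows $\Phi^{2^j}$ almost surely
stabilize on every bounded space-time set, and we take their limit as
the definition of $\Phi$ in $\bbR^d$. Translated balls give the same
limit, so $\Phi$ commutes with translations. The operators
$U_tF\equiv F\circ\Phi_t$ are strong limits of unitary groups, and so
they form a unitary group on $L^2(\mu)$. Summing over dyadic scales
shows that (a) holds for $\Psi=\Phi$, both in $\bbR^d$ and on every
torus with $L\ge10r$. Then (b) holds for $\Phi$ as well. Approximating
$U_tF$ by the $\cF_{r+1}$-measurable function
$\bbE[F|\cF_{r/2}]\circ\Phi^r_t$, we find
\begin{equation}\label{UA}
\tn{U_tF}\le C_T\big(\tn F+\|F\|_\infty\big),\qquad|t|\le T .
\end{equation}

Finally, let $\zeta$ stand for either one particle or an ordered pair
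of distinct particles. We keep the notation $\sigma$ for the
corresponding product measure, and denote by $\Div$ the divergence on
the phase space of $\zeta$ with respect to $\sigma$. For $f$ with
bounded spatial support we put
\[
[f,h](\omega)\equiv\sum_{\zeta\subset\omega}f(\zeta)\,h(\omega\setminus\zeta).
\]
The number of nonzero terms is bounded because of the hard cores. So
\eqref{gnz} gives $\|[f,h]\|\le C\|f\|_{L^2(\sigma)}\|h\|$, and
therefore $\tn{[f,h]}\le C\|f\|_{L^2(\sigma)}\tn h$, with $C$ depending
on the spatial support of $f$.

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\psi\in H^1$ be conserved. Treating real and imaginary parts
separately, we can assume that all functions are real. Put
$\ell(F)\equiv\la F,\psi\ra_H$. By \eqref{embed} and \eqref{UA},
applied to $F-\bbE[F|\cF_r]$, we have $\ell(U_tF)=\ell(F)$ for all
bounded $F\in\cA$.

The gradient $b$ is determined almost everywhere by \eqref{H1}. Since
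translations act trivially on $H$, it is translation covariant, and
\begin{equation}\label{bL2}
\bbE\sum_{x_i\in B_r}|b_i|^2=Cr^d .
\end{equation}
Let $b_\zeta$ be the tuple of the $b_i$ with $\xi_i\in\zeta$. For a
smooth compactly supported vector field $(0,w)$ with no spatial
component, and for bounded $h\in\cA$, we have
\begin{equation}\label{ibp}
\ell\big([\Div(0,w),h]\big)
=-\bbE\sum_{\zeta\subset\omega}h(\omega\setminus\zeta)\,w(\zeta)\cdot b_\zeta .
\end{equation}
For one particle this follows from \eqref{H1} and \eqref{embed}. For
pairs, we approximate $w$ in $C^1$ by sums of products and use
$[f_1\otimes f_2,h]=[f_1,[f_2,h]]$. We will write $b_i(t)$ and
$b_\zeta(t)$ for the values of $b$ at the same particles in the
configuration $\Phi_t\omega$.

The rest of the argument is divided into several lemmas. Let
$\varphi_t$ be the flow of $\zeta$ in the absence of other particles.
Take $T>0$ and a ball $O$ in the phase space of $\zeta$ such that no
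$\zeta\in\bar O$ overlaps or is in contact at time $0$, or has a
grazing collision during $[0,T]$. Call $t\in[0,T]$ {\it regular} if no
$\zeta\in\bar O$ is in contact at time $t$. Then $\varphi_t$ is a
$\sigma$-preserving diffeomorphism near $\bar O$. Let
\[
\cE=\cE(O,T)\equiv\big\{\eta:\ \dist(\varphi_t\zeta,\Phi_t\eta)>1
\text{ for all }\zeta\in\bar O,\ t\in[0,T]\big\},
\]
where the distance is that between centers. Lemma \ref{local}(a) shows
that $1_\cE\in\cA$, with a norm bounded uniformly for bounded $T$.

\begin{lemma}\label{transport}
Let $t$ be regular, let $h\in\cA$ be bounded and vanish outside $\cE$,
and let $f,w$ be smooth and compactly supported in $O$. Then
\begin{equation}\label{push}
U_{-t}[f,h]=[f\circ\varphi_{-t},U_{-t}h].
\end{equation}
Moreover, the vector field $Z\equiv(D\varphi_t)^{-1}(0,w)$ satisfies
\begin{equation}\label{key}
\ell\big([\Div Z,h]\big)
=-\int\bbE\big[h(\eta)\,w(\zeta)\cdot b_\zeta(t)\big]\,d\sigma(\zeta),
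\end{equation}
where $b_\zeta(t)$ is computed for $\omega=\eta\cup\zeta$.
\end{lemma}

\begin{proof}
For almost all $(\zeta,\eta)\in O\times\cE$ we have
$\Phi_t(\eta\cup\zeta)=\Phi_t\eta\cup\varphi_t\zeta$, since this is
true for $\Phi^{2^j}$ with $j$ large. So for bounded $G$, \eqref{gnz}
and the invariance of $\mu$ and $\sigma$ give
\begin{align*}
\bbE\big[[f,h]\,U_tG\big]
&=\int f(\zeta)\,\bbE\big[h(\eta)G(\Phi_t\eta\cup\varphi_t\zeta)\big]\,d\sigma\\
&=\int f(\varphi_{-t}\zeta)\,\bbE\big[(U_{-t}h)(\eta)G(\eta\cup\zeta)\big]\,d\sigma .
\end{align*}
This is \eqref{push}. Since
$(\Div Z)\circ\varphi_{-t}=\Div(0,w\circ\varphi_{-t})$, the left side of
\eqref{key} equals $\ell([\Div(0,w\circ\varphi_{-t}),U_{-t}h])$. We
apply \eqref{ibp} to it and undo the change of variables.
\end{proof}

Note that $h$ is never differentiated in this lemma. For this reason
the singularities of the motion of the other particles play no role.

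Recall that a {\it Jacobi field} $(J_i(t))$ is a solution of the
linearized equations of motion, with $J_i$ the variation of $x_i$. Each
$J_i$ is affine between collisions. Suppose that particles $1$ and $2$
collide with $\nu\equiv x_1-x_2$ and incoming relative velocity
$v\equiv v_1-v_2$. Then $J_1+J_2$ continues affinely, while
$K\equiv J_1-J_2$ obeys
\begin{equation}\label{jac}
K^+=R_\nu K^-,\qquad
\dot K^+=R_\nu\big(\dot K^-+2|v\cdot\nu|\,V^*VK^-\big).
\end{equation}
Here $R_\nu y\equiv y-2(y\cdot\nu)\nu$ and
$Vy\equiv y-v\,(y\cdot\nu)/(v\cdot\nu)$. This is obtained by
differentiating $v^+=R_\nu v$, the variation of $\nu$ being $VK^-$ (see
\cite{SC}). The matrix $V^*V$ is symmetric, so for two Jacobi fields of
a finite system the symplectic product $J\cdot\dot J'-\dot J\cdot J'$ is
constant. It is also non-negative, so
\begin{equation}\label{mono}
J_1\cdot\dot J_1+J_2\cdot\dot J_2\quad\text{does not decrease at the collision.}
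\end{equation}

\begin{lemma}\label{jacobi}
For almost every $\omega$ there is a Jacobi field along $\Phi_t\omega$
such that $J_i(t)=b_i(t)$ for all $i$ and all rational $t$.
\end{lemma}

\begin{proof}
Let $0=t_0<t_1<t_2=T$ be regular, and assume that no $\zeta\in\bar O$
has a collision in $[0,t_1]$. Then
$(D\varphi_{t_1})^{-1}(0,w)=(-t_1w,w)$. So for any smooth $w_2$ with
compact support in $O$ there are $w_0,w_1$ of the same kind such that
the fields $Z_l\equiv(D\varphi_{t_l})^{-1}(0,w_l)$ add up to zero. By
\eqref{key},
\[
\int\bbE\Big[h(\eta)\sum_{l=0}^2w_l(\zeta)\cdot b_\zeta(t_l)\Big]d\sigma=0 .
\]
Let $J$ be the Jacobi field along $\varphi_t\zeta$ with
$J(t_0)=b_\zeta(t_0)$ and $J(t_1)=b_\zeta(t_1)$. Its symplectic product
with the Jacobi field having initial data $Z_l$ equals $J(t_l)\cdot w_l$,
and hence $\sum_lJ(t_l)\cdot w_l=0$. We subtract this from the sum
above. Since $w_2$ and $h$ are arbitrary, we find that
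$b_\zeta(t_2)=J(t_2)$ almost everywhere on $O\times\cE$.

By \eqref{gnz} and the invariance of $\mu$, this relation holds almost
surely for all $\zeta\subset\omega$, all rational $O,t_1,t_2$ as above
with $(\zeta,\omega\setminus\zeta)\in O\times\cE$, and all rational
shifts of time. If $\zeta$ meets no other particle during $[0,t_2]$,
then its removal does not affect the other particles during this time,
as one sees from the partial flows. So $\omega\setminus\zeta\in\cE$ for
all small $O$ containing $\zeta$. Almost surely no collision occurs at
a rational time. The case of one particle now shows that $b_i$ is
affine on the rational times of each free flight. The case of a pair
shows that these affine functions are matched by \eqref{jac} at each
collision.
\end{proof}

The next lemma is a Liouville theorem for this Jacobi field.

\begin{lemma}\label{liouville}
Almost surely, $\dot J_i=0$ on $[0,1]$ for all $i$.
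\end{lemma}

\begin{proof}
Fix an integer $T\ge1$ and let $R$ be large. Let $D_i(t)$ be the
infimum of the lengths of the collision paths which end at particle $i$
at time $t$, and start at a time in $[0,1]$ at some particle $j$ with
$x_j(0)\in B_R$. Put $\kappa_i\equiv(1-D_i/T)_+$. Then
$|\dot\kappa_i|\le1/T$ and $\kappa_i=0$ outside $(-T,T+1)$. Also,
$\kappa_i=\kappa_j$ at any collision of $i$ and $j$. By Lemma
\ref{local}(b) with $r=8R$, there is an event $\Omega_R$, with
$\mu(\Omega_R)\to1$ as $R\to\infty$, on which $\kappa_i(t)>0$ implies
$x_i(t)\in B_{2R}$.

On $\Omega_R$, the function $Q\equiv\sum_i\kappa_i^2J_i\cdot\dot J_i$
involves finitely many particles and collisions. It vanishes at $-T$
and $T+1$, and its jumps are non-negative by \eqref{mono}. Between
jumps,
\[
\dot Q=\sum_i\big(\kappa_i^2|\dot J_i|^2+2\kappa_i\dot\kappa_iJ_i\cdot\dot J_i\big)
\ge\sum_i\big(\tfrac12\kappa_i^2|\dot J_i|^2-2\dot\kappa_i^2|J_i|^2\big).
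\]
Integration in time yields
\[
\sum_{x_i(0)\in B_R}\int_0^1|\dot J_i|^2dt
\le\frac4{T^2}\int_{-T}^{T+1}\sum_{x_i(t)\in B_{2R}}|J_i(t)|^2\,dt
\qquad\text{on }\Omega_R .
\]
The last integral is a limit of Riemann sums over rational times. By
Fatou's lemma and \eqref{bL2}, the right side has expectation at most
$CR^d/T$.

Let $\epsilon_i\equiv\min\{1,\int_0^1|\dot J_i|^2dt\}$. Translation
invariance gives $\bbE\sum_{x_i(0)\in B_R}\epsilon_i=\epsilon R^d$ for a
constant $\epsilon$, and this sum never exceeds $CR^d$. Therefore
$\epsilon\le C/T+C(1-\mu(\Omega_R))$. Letting $R\to\infty$ and then
$T\to\infty$, we obtain $\epsilon=0$.
\end{proof}

We now return to $\psi$. The restriction of $\ell$ to
$\cF_r$-measurable functions has the form $\ell(F)=\bbE[\psi_rF]$, with
$\psi_r$ being $\cF_r$-measurable and
\begin{equation}\label{dens}
\bbE\psi_r=0,\qquad\|\psi_r\|\le Cr^{d/2}.
\end{equation}

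\begin{lemma}\label{move}
Let $r>R+4$. We have $\psi_r(\eta\cup(x,v))=\psi_r(\eta\cup(x',v))$ for
almost all $(\eta,x,x',v)$ such that $x,x'\in B_R$ are at distance more
than $1$ from $\eta$, and all clusters of $\eta$ which meet $B_{R+2}$
lie in $B_{r-2}$.
\end{lemma}

\begin{proof}
Let $\zeta$ be one particle, $\bar O\subset B_{r-1}\times\bbR^d$, and
$w\in C_c^\infty(O;\bbR^d)$. Let $h$ be bounded and $\cF_r$-measurable,
and let it vanish unless $\eta$ is at distance more than $1$ from the
spatial projection of $\bar O$. We have
$t(w,0)=(0,w)-(D\varphi_t)^{-1}(0,w)$. For rational $t\in(0,1)$, Lemmas
\ref{jacobi} and \ref{liouville} give $b_\zeta(t)=b_\zeta(0)$ on
$O\times\cE(O,t)$, and so \eqref{key} shows that
\[
\ell\big([\nabla_x\cdot w,\,h1_{\cE(O,t)}]\big)=0 .
\]
As $t\to0$, the functions $h1_{\cE(O,t)}$ tend to $h$ almost surely and
stay bounded in $\cA$. By \eqref{embed} and \eqref{gnz},
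\[
\int(\nabla_x\cdot w)(\xi)\,\bbE\big[h(\eta)\psi_r(\eta\cup\xi)\big]\,d\sigma(\xi)=0 .
\]
Consider $\psi_r$ as a locally integrable function on the open set of
configurations of a given number of particles in $B_r$ with all
distances above $1$. We have shown that its distributional gradient in
each position that lies in $B_{r-1}$ is zero. Hence, after modification
on a null set, $\psi_r$ is constant along every continuous motion of
the particles in $B_{r-1}$ that keeps them in $B_{r-1}$, keeps all
distances above $1$, and fixes all velocities.

It remains to find such a motion from $\eta\cup(x,v)$ to
$\eta\cup(x',v)$. Let $\eta_0$ be the union of the clusters that meet
$B_{R+2}$. For $\lambda\in[0,1]$ and $y\in B_R$, consider the map
\[
P_{y,\lambda}(y')\equiv y'+\lambda\,\frac{y'-y}{|y'-y|}.
\]
It does not decrease distances, because $y'\mapsto(y'-y)/|y'-y|$ is the
gradient of a convex function. It moves points by at most $1$, so
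$P_{y,\lambda}\eta_0$ lies in $B_{r-1}$ and is at distance more than $1$
from $\eta\setminus\eta_0$. First we keep the additional particle at
$x$ and apply $P_{x,\lambda}$ to $\eta_0$, with $\lambda$ going from $0$
to $1$. Next we move the additional particle to $x'$ along a curve
$y(\cdot)$ in $B_R$ that avoids the centers of $\eta$, which is
possible since $d\ge2$. During this stage the particles of $\eta_0$ are
placed at $P_{y,1}\eta_0$, at distance more than $1$ from $y$. Finally
we use $P_{x',\lambda}$ with $\lambda$ going from $1$ to $0$.
\end{proof}

We will use this lemma with $x$ and $x'$ far apart, together with the
following product rule.

\begin{lemma}\label{leibniz}
If $F,G$ are bounded and local, then the average of $\ell(F\tau_yG)$
over $R<|y|<2R$ tends to $\ell(F)\,\bbE G+\ell(G)\,\bbE F$ as
$R\to\infty$.
\end{lemma}

\begin{proof}
Since $\ell(1)=0$ and $\ell(\tau_yG)=\ell(G)$, we can assume
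$\bbE F=\bbE G=0$. The squared $H$-norm of the average of $F\tau_yG$ is
the average over $y,y'$ of
\[
\int\Cov\big(F\tau_yG,\ \tau_xF\,\tau_{x+y'}G\big)\,dx .
\]
By \eqref{mix}, the region $|x|>10R$ contributes $o(1)$. In the
remaining region the covariance is $O(e^{-cR^{1/4}})$ unless each of
the points $0,y$ is within $R^{1/4}$ of one of the points $x,x+y'$. For
a given $y$, this confines $(x,y')$ to a set of measure $O(R^{d/2})$,
whose contribution to the average is $O(R^{-d/2})$.
\end{proof}

We can now finish the proof of Theorem \ref{rigid}. Let $f(v)$ and
$g(x)$ be bounded, with $g$ compactly supported. Let $h$ be bounded and
local, and let it vanish unless $\dist(\eta,\supp g)>1$. Fix another
such pair $g',h'$ with $\int g'dx=\bbE h'=1$. Put $F\equiv[fg,h]$ and
$F'\equiv[fg',h']$. For large $|y|$ we claim that
\begin{equation}\label{swap}
\ell(F\,\tau_yh')=\ell(h\,\tau_yF')\int g\,dx .
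\end{equation}
Indeed, by \eqref{gnz} the difference of the two sides is, for all
large $r$,
\[
z\iiint f(v)g(x)g'(x'-y)\,\bbE\Big[h\,\tau_yh'\,
\big(\psi_r(\eta\cup(x,v))-\psi_r(\eta\cup(x',v))\big)\Big]M(v)\,dx\,dx'dv .
\]
Lemma \ref{move}, \eqref{chain} and \eqref{dens} bound this by
$C_yr^{d/2}e^{-cr}$, and \eqref{swap} follows as $r\to\infty$.

The functional $f\mapsto\ell(F')-z\,\ell(h')\int fM\,dv$ is bounded on
$L^2(M\,dv)$, so it equals $z\int fc\,M\,dv$ for some
$c\in L^2(M\,dv)$. Applying Lemma \ref{leibniz} to \eqref{swap}, we get
\begin{equation}\label{lingnz}
\ell([fg,h])=\ell(h)\int fg\,d\sigma+\bbE h\int fg\,c\,d\sigma .
\end{equation}
On the other hand, write $c(\zeta)$ for the sum of $c(v)$ over the
particles of $\zeta$. For any bounded $f(\zeta)$ of bounded spatial
support and bounded $h\in\cA$, such that $\eta\cup\zeta$ has no overlaps
when $f(\zeta)h(\eta)\ne0$, formula \eqref{gnz} gives
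\begin{equation}\label{onebody}
\la[f,h],q[c]\ra_H=\la h,q[c]\ra_H\int f\,d\sigma
+\bbE h\int f(\zeta)c(\zeta)\,d\sigma .
\end{equation}
Let $\ell'$ and $\psi_r'$ be defined like $\ell$ and $\psi_r$, with
$\psi-q[c]$ in place of $\psi$. By \eqref{lingnz} and \eqref{onebody},
$\ell'([fg,h])=\ell'(h)\int fg\,d\sigma$. This says that
$\psi'_r(\eta\cup\xi)=\psi_r'(\eta)$ for almost every non-overlapping
$\eta\cup\xi$ with $x\in B_{r-1}$. Removing particles one at a time, we
see that $\psi'_r$ depends only on the particles outside $B_{r-1}$. For
any local $G$, \eqref{mix} and \eqref{dens} then give
$\ell'(G)=\Cov(G,\psi_r')\to0$ as $r\to\infty$. Hence $\psi=q[c]$.

It remains to identify $c$. Take any non-grazing collision of a pair, a
small $t>0$, and a small ball $O$ about the state of the pair a time
$t/2$ before the collision. Then $\mu(\cE(O,t))>0$, because a fixed ball
is empty with positive probability and trajectories are continuous. We
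apply \eqref{onebody} to $[f,1_\cE]$ and to its image under
\eqref{push}. The invariance of $\ell$ gives
$\int f(\zeta)(c(\zeta)-c(\varphi_t\zeta))\,d\sigma=0$ for all
$f\in C_c^\infty(O)$. Thus $c(v_1)+c(v_2)$ is preserved in almost every
collision.

The conclusion is now classical. The last property is invariant under
translations in $v$, so by mollification we can assume that $c$ is
smooth. Then $c(v+w)+c(v-w)$ depends only on $v$ and $|w|$, and so
$\nabla c(v_1)-\nabla c(v_2)$ is always parallel to $v_1-v_2$. After
subtracting a combination of $c_1,\dots,c_{d+1}$, we can assume that
$\nabla c$ vanishes at two points $v_1\ne v_2$. Then $\nabla c(v)$ is
parallel to both $v-v_1$ and $v-v_2$, so it vanishes off a line and
hence everywhere. This shows that $\psi\in\cQ$.
\end{proof}

\section{Fluctuations of the weakly perturbed gas}\label{fluctsec}

In this section we prove Theorem \ref{fixed}. By compactness, it is
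enough to consider sequences $L\to\infty$ along which
$\theta=\theta_L$ has a limit $\theta_\infty\in(0,\infty)$. The symbols
$\la\cdot,\cdot\ra$, $\|\cdot\|$ and $\tn\cdot$ now refer to $\mu_L$.
We fix $k$, let $e(x)\equiv e^{-ik\cdot x/L}$, and put
\[
\widehat F\equiv L^{-d/2}\int_{\bbT_L}e(x)\,\tau_x(F-\bbE F)\,dx .
\]

\begin{lemma}\label{fields}
We have $\|\widehat F\|+\la\widehat F,S\widehat F\ra^{1/2}\le C\tn F$,
uniformly in $L$ and $s$. If $F,G\in L^2(\mu)$ are local, then
$\la\widehat F,\widehat G\ra\to\la F,G\ra_H$.
\end{lemma}

\begin{proof}
We have $\la\widehat F,\widehat G\ra=\int e(x)\Cov(F,\tau_xG)\,dx$, so
the second claim follows from \eqref{mix} and dominated convergence.
For $\cF_r$-measurable $F$ this formula also gives
$\|\widehat F\|\le Cr^{d/2}\|F\|$, by \eqref{mix} if $r\le L/10$ and
trivially otherwise.

Let $\omega^i$ be $\omega$ after a kick of particle $i$. This kick
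affects $\tau_xF$ only if $|x-x_i|<r$. By the Cauchy--Schwarz
inequality and translation invariance,
\[
\la\widehat F,S\widehat F\ra
=\frac12\bbE\sum_i|\widehat F(\omega^i)-\widehat F(\omega)|^2
\le Cr^d\,\bbE\sum_{x_i\in B_r}|F(\omega^i)-F(\omega)|^2\le Cr^{2d}\|F\|^2 .
\]
For general $F$ we sum these bounds over the increments of
$\bbE[F|\cF_{2^j}]$.
\end{proof}

We call $F_L$ a {\it torus version} of $F\in\cA$ if there are
$\cF_r$-measurable functions $F^r$, independent of $L$, such that
$\|F-F^r\|_{L^2(\mu)}$ and $\|F_L-F^r\|_{L^2(\mu_L)}$ are $O(r^{-2d})$,
uniformly in $L\ge10r$. Then $\tn{F_L}$ is bounded, and dyadic summation
gives $\|\widehat{F_L}-\widehat{F^r}\|=O(r^{-d})$. We will write
$\widehat F$ for $\widehat{F_L}$. The second claim of Lemma
\ref{fields} extends to such functions. By Lemma \ref{local}, they
include $F\circ\Phi_t$ for any bounded local $F$.

The next lemma is our substitute for the criterion of
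\cite{CKRZ,KSZ}. As there, the energy inequality bounds the $H^1$ norm,
and a solution with bounded $H^1$ norm follows the free evolution over
times of order one on the fast scale. We formulate this for the
resolvent, as was done for passive scalars in \cite{Wei}.

\begin{lemma}\label{relax}
Let $W\in\cA$ have a torus version, and let
$u\equiv(1-\cL)^{-1}\widehat W$. Along a subsequence, there is
$\psi\in\cQ$ such that $\la\widehat F,u\ra\to\la F,\psi\ra_H$ for every
$F\in\cA$ with a torus version.
\end{lemma}

\begin{proof}
For each $L$ the operator $S$ is bounded, so $\cL$ has the same domain
as $X$. Multiplying the equation
\begin{equation}\label{res}
u-LXu+nSu=\widehat W
\end{equation}
by $u$, we obtain
\begin{equation}\label{energy}
\|u\|^2+n\la u,Su\ra=\Re\la\widehat W,u\ra\le C .
\end{equation}
By separability, there is a subsequence along which
$\la\widehat F,u\ra$ converges for all local $F$. The limit is at most
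$C\|F\|_H$ in absolute value, so it equals $\la F,\psi\ra_H$ for some
$\psi\in H$. The convergence extends to all $F$ with a torus version.
By Theorem \ref{rigid}, we only need to show that $\psi$ is conserved
and lies in $H^1$.

Let $F$ be bounded and local, and let
$G\equiv\int_0^tF\circ\Phi_{t'}\,dt'$ on the torus. Lemma \ref{local}
gives $\tn G\le C$, and $X\widehat G=\widehat{F\circ\Phi_t}-\widehat F$.
By \eqref{res}, \eqref{energy}, and Lemma \ref{fields},
\[
|\la X\widehat G,u\ra|=\frac1L\big|\la\widehat G,u+nSu-\widehat W\ra\big|
\le\frac CL+\frac nL\la\widehat G,S\widehat G\ra^{1/2}\la u,Su\ra^{1/2}
\le\frac{C(1+\sqrt n)}L .
\]
This tends to zero by \eqref{rate}, so $\psi$ is conserved.

Since $\cL$ commutes with translations, $\tau_yu=\overline{e(y)}u$. With
$\tilde u\equiv L^{d/2}u$, it follows that
$\la\widehat F,u\ra=\la F,\tilde u\ra$, and that the dissipation in
\eqref{energy} is spread uniformly over the torus. That is,
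\begin{equation}\label{locdis}
\bbE\sum_{x_i\in B_r}\overline{\tilde u}\,(1-e^{-s\Gamma_i})\tilde u
=|B_r|\,\la u,Su\ra\le\frac{Cr^d}n .
\end{equation}
The quadratic form of $\Gamma_i$ is $\bbE|\nabla_{v_i}\cdot|^2$. For
$\lambda\ge0$ we have $\lambda e^{-2s\lambda}\le(1-e^{-s\lambda})/s$
and $(1-e^{-s\lambda})^2\le1-e^{-s\lambda}$. Since $ns=\theta$,
\eqref{locdis} yields
\[
\bbE\sum_{x_i\in B_r}|\nabla_{v_i}e^{-s\Gamma_i}\tilde u|^2\le\frac{Cr^d}\theta,
\qquad
\bbE\sum_{x_i\in B_r}|(1-e^{-s\Gamma_i})\tilde u|^2\le\frac{Cr^d}n\to0 .
\]
Let $w_i=w(\xi_i,\omega\setminus\xi_i)$, where $w$ is a finite sum of
products $fh$ as in \eqref{H1} with each $f$ supported in
$B_r\times\bbR^d$. Put $F\equiv\sum_i(\nabla_{v_i}-v_i)\cdot w_i$. In the
$i$th term of $\la F,\tilde u\ra$ we replace $\tilde u$ by
$e^{-s\Gamma_i}\tilde u$ and integrate by parts in $v_i$. In the limit,
the last two bounds give
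\[
|\la F,\psi\ra_H|^2\le\frac{Cr^d}{\theta_\infty}\,\bbE_\mu\sum_i|w_i|^2 .
\]
The Riesz representation theorem now provides $b$ satisfying
\eqref{H1}, so $\psi\in H^1$.
\end{proof}

We next need the conservation laws. The fields $Y_a$ with $a\ge1$ jump
at collisions, so we first modify them slightly. Let $\gamma_0=0$,
$\gamma_1=\dots=\gamma_d=1$, and $\gamma_{d+1}=2$, so that
$A_\theta=A_0-\theta\diag(\gamma_a)$.

\begin{lemma}\label{currents}
There are $\widetilde Y_a$ in the domain of $X$, and $\bbR^d$-valued
$j_a\in\cA$ with torus versions, such that
$S\widetilde Y_a=(1-e^{-s\gamma_a})\widetilde Y_a$ and
\begin{equation}\label{cons}
\|\widetilde Y_a-Y_a\|+\|\widetilde Y_a-\widehat{q_a}\|
+\|LX\widetilde Y_a+ik\cdot\widehat{j_a}\|\to0 .
\end{equation}
The orthogonal projection of $-ik\cdot j_a$ onto $\cQ$ is
$\sum_b(A_0)_{ab}q_b$.
\end{lemma}

\begin{proof}
Let $\delta_{ij}$ be the minimum, over all sequences of distinct
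particles leading from $i$ to $j$, of the sum of the gaps
$|x_l-x_{l'}|-1$ between consecutive members (with $\delta_{ii}=0$).
Put
\[
\pi_{ij}\equiv\frac{(1-\delta_{ij})_+}{\sum_l(1-\delta_{il})_+},\qquad
e_i\equiv\sum_j\pi_{ij}e(x_j),\qquad
\widetilde Y_a\equiv L^{-d/2}\sum_ie_i\,c_a(v_i).
\]
The weights $\pi_{ij}$ are Lipschitz functions of the positions. They
depend only on the cluster of $i$ and vanish for $j$ outside it, and
their derivatives are bounded by a polynomial in the size of this
cluster. If $i$ and $i'$ are in contact, then $e_i=e_{i'}$. Since $c_a$
is a collision invariant, $\widetilde Y_a$ is absolutely continuous
along trajectories, and so it lies in the domain of $X$. The formula
for $S\widetilde Y_a$ holds because $\Gamma_ic_a(v_i)=\gamma_ac_a(v_i)$.

Let
\[
\bar v_i\equiv\sum_j\big((X\pi_{ij})(x_j-x_i)+\pi_{ij}v_j\big),\qquad
j_a\equiv\sum_i\alpha(x_i)c_a(v_i)\bar v_i,
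\]
where $X\pi_{ij}\equiv\sum_lv_l\cdot\nabla_{x_l}\pi_{ij}$, and $x_j-x_i$
is the shortest representative on the torus. In $\bbR^d$, $\bar v_i$ is
the velocity of the point $\bar x_i\equiv\sum_j\pi_{ij}x_j$. Taylor
expansion and $\sum_j\pi_{lj}=1$ give
\[
e_l=e(x_l)\big(1+L^{-1}r_l\big),\qquad
LXe_l=e(x_l)\big(-ik\cdot\bar v_l+L^{-1}r_l'\big).
\]
Here $\bar v_l$, $r_l$ and $r_l'$ are translation invariant functions of
particle $l$ and its cluster. They are bounded, uniformly in $L$, by a
polynomial in the size of the cluster and the speeds of its members.

For any function $a_l$ with these properties, let
$F\equiv\sum_l\alpha(x_l)a_l$. Restricting $F$ to the event that the
clusters meeting $B_1$ lie in $B_{r-2}$ gives an $\cF_r$-measurable
function, and by \eqref{chain} the error in $L^2$ is $O(e^{-cr})$. So
$\tn F\le C$, and $j_a$ has a torus version. Moreover, $\widehat F$
equals $L^{-d/2}\sum_le(x_l)a_l$ times the number
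$\int\alpha\bar e\,dx$, which tends to $1$. Lemma \ref{fields} now gives
\eqref{cons}.

We turn to the projection. The $q_a$ are orthogonal in $H$, with Gram
matrix $\Sigma$. Skew-adjointness of $X$ and \eqref{cons} imply
\begin{equation}\label{sym}
\la j_a,q_b\ra_H=\la q_a,j_b\ra_H .
\end{equation}
We have $\bar v_i=\sum_lP_{il}v_l$, where the matrices
$P_{il}\equiv\partial\bar x_i/\partial x_l$ depend only on the positions
and satisfy $\sum_lP_{il}=I$. By isotropy,
$\bbE\sum_i\alpha(x_i)P_{ii}=\tilde pI$ for a number $\tilde p$. Let
$\mathbf e_1,\dots,\mathbf e_d$ be the standard basis of $\bbR^d$.
Integrating over the Gaussian velocities, and using
$\int c_{d+1}M\,dv=0$ and $\int c_{d+1}\,v\otimes v\,M\,dv=I$, we find
for $1\le a\le d$ that
\[
\la j_0,q_a\ra_H=\rho\,\mathbf e_a,\qquad
\la j_{d+1},q_a\ra_H=\tilde p\,\mathbf e_a,\qquad
\bbE j_a=\tilde p\,\mathbf e_a .
\]
By \eqref{sym}, also $\la j_a,q_0\ra_H=\rho\,\mathbf e_a$ (which shows
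that $\chi>0$) and $\la j_a,q_{d+1}\ra_H=\tilde p\,\mathbf e_a$. All
other products vanish by the symmetry $v\mapsto-v$. Dividing by the
entries of $\Sigma$, we obtain the coefficients of \eqref{euler} with
$\tilde p$ in place of $p$.

Finally, on the torus $z\,\partial_z\bbE j_1=\Cov(j_1,N)$. By Lemma
\ref{fields}, whose proof also applies with $k=0$, this tends to
$\la j_1,q_0\ra_H=\rho\,\mathbf e_1$ and is bounded uniformly over
smaller activities. So
$\tilde p(z)-\tilde p(z_0)=\int_{z_0}^z\rho(z')\,dz'/z'$. By \eqref{gnz}
and \eqref{chain}, $\tilde p(z_0)\to0$ as $z_0\to0$, and hence
$\tilde p=p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
Fix $a$ and let $W\equiv-ik\cdot j_a-\sum_b(A_0)_{ab}q_b$, which is
orthogonal to $\cQ$. Let $u$ and $\psi=\sum_b\beta_bq_b$ be given by
Lemma \ref{relax}. We multiply \eqref{res} by
$\sum_b\beta_b\widetilde Y_b$, move $X$ and $S$ to this factor, and pass
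to the limit using Lemma \ref{currents}. Since
$n(1-e^{-s\gamma_b})\to\theta_\infty\gamma_b$, the result is
\[
\|\psi\|_H^2+\Big\la-ik\cdot\sum_b\beta_bj_b,\psi\Big\ra_H
+\theta_\infty\sum_b\gamma_b|\beta_b|^2\|q_b\|_H^2=\la\psi,W\ra_H=0 .
\]
The second term is purely imaginary by \eqref{sym}, so $\psi=0$. This
is true for every subsequential limit, and therefore
$\la\widehat W,u\ra\to0$. By \eqref{energy},
\begin{equation}\label{vanish}
\|u\|^2+n\la u,Su\ra\to0 .
\end{equation}

The last step is a standard martingale argument (see \cite{KL}). Let
$\omega(t)$ be the stationary process generated by $\cL$. For any $F$ in
the domain of $\cL$,
\[
\cM_F(t)\equiv F(\omega(t))-F(\omega(0))-\int_0^t\cL F(\omega(t'))\,dt'
\]
is a martingale with $\bbE|\cM_F(t)|^2=2tn\la F,SF\ra$. Taking $F=u$ and
using $\widehat W=u-\cL u$ and \eqref{vanish}, we obtain the
Boltzmann--Gibbs principle
\begin{equation}\label{BG}
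\bbE\Big|\int_0^t\widehat W(\omega(t'))\,dt'\Big|^2
\le C(1+t^2)\|u\|^2+Ctn\la u,Su\ra\to0 .
\end{equation}
Now take $F=\widetilde Y_a$ and let $\cM_a\equiv\cM_F$. Then
$\bbE|\cM_a(t)|^2\le4\theta t\|\widetilde Y_a\|^2\le C\theta t$. By Lemma
\ref{currents}, $\cL\widetilde Y_a-(A_\theta Y)_a-\widehat W$ and
$\widetilde Y_a-Y_a$ tend to zero in $L^2(\mu_L)$. Together with
\eqref{BG}, this gives \eqref{sde} with $\bbE|\cR(t)|^2\to0$, uniformly
for bounded $t$.

To obtain the last claim we multiply \eqref{sde} by $Y(0)^*$ and take
expectations. The martingale term vanishes and
$\bbE\,Y(0)Y(0)^*\to\Sigma$, so Gronwall's inequality completes the
proof.
\end{proof}

\end{document}
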